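\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newenvironment{proof}{\noindent{\em Proof.} }{\hfill$\square$\medskip}

\newcommand{\PSPACE}{\mathrm{PSPACE}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\hole}{\bullet}
\newcommand{\ov}{\bar v}

\begin{document}

\title{Context unification is $\PSPACE$--complete}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\paragraph{ACM Classification}
F.2.2, F.4.1, F.4.2.\\
{\bf Subject Descriptor} Equations over Trees.

\begin{abstract}
Context unification is the problem of solving equations between terms in
which unknowns may stand for terms with one hole. By a theorem of Je\.z it
belongs to $\PSPACE$, whereas the best lower bound has been $\NP$--hardness.
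We close this gap: the problem is $\PSPACE$--complete. The lower bound uses
no constraints on the unknowns, and it holds over a fixed signature of five
symbols. The same construction gives solvable equations all of whose solutions
have doubly exponential size.
\end{abstract}

\section{Introduction}

Context unification was introduced in the 1990's by Comon \cite{com98} and by
Schmidt-Schau{\ss}, see \cite{ss02}. It has applications in term rewriting and
in the semantics of natural language \cite{com98,npr97}. The problem contains
the satisfiability of word equations, which is decidable by Makanin's theorem
\cite{mak77} and in $\PSPACE$ by Plandowski's \cite{pla04}. It is a restricted
form of second-order unification, which is undecidable \cite{gol81}. Its own
decidability stayed open for two decades, until Je\.z \cite{jez14} gave an
algorithm working in polynomial space.

The exact complexity has remained open. To our knowledge the best lower bound
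is $\NP$--hardness, which holds already for matching \cite{sss04}. Several
fragments and variants are known to be in $\NP$. They include stratified
context unification and bounded second-order unification \cite{lsv11},
well-nested context unification \cite{lnv05}, and equations with one context
variable \cite{ggst10}. A standard way to obtain such a bound is to compress a
smallest solution. This method goes back to Plandowski and Rytter \cite{pr98}.
For context equations of size $n$, Je\.z's algorithm yields a tree grammar of
size polynomial in $n$ and $\log N$, where $N$ is the size of a smallest
solution \cite{jez14}. A singly exponential bound on $N$ would therefore put
the whole problem in $\NP$.

We show that context unification is $\PSPACE$--complete, and that $N$ can be
doubly exponential. If the unknowns are subject to regular constraints, then
$\PSPACE$--hardness is immediate from Kozen's theorem on intersections of
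automata \cite{koz77}. Here no constraints are available, so the computation
has to be carried by the equation itself.

Our proof passes through a one-player game on a directed graph. Every vertex
carries a pointer, and the player follows the pointers. The vertices are
grouped into modes, and only pointers of the current mode may be changed. One
side of the equation is the spanning tree formed by the pointers. The other
side displays the unknowns of the current mode. The unknowns of all other
modes are hidden inside these, by means of suffix conditions. A winning play
gives a solution rather directly. The converse takes more work, because an
arbitrary solution may use several pointers of one vertex at the same time.
We show that this forces a duplicated subterm, and we design the graph so that
the duplicate is detected.

Some ingredients have well-known ancestors. Removing a prefix from an unknown
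is a Nielsen transformation; for contexts see Levy \cite{lev96}. Following a
position through the occurrences of the unknowns is an argument from
\cite{pr98}. The pointer trees are the last-exit trees of a walk, as used in
the theory of random spanning trees \cite{ald90,bro89}. The way in which our
suffix conditions reproduce themselves is modelled on the renormalization of
interval translation maps by Bruin and Troubetzkoy \cite{bt03}. The proofs
below rely on only two results from the literature: the upper bound of
\cite{jez14}, and a hardness theorem of Gopalan, Kolaitis, Maneva and
Papadimitriou \cite{gkmp09}.

\section{Terms and Contexts}

We fix the signature $\Sigma=\{j,f,g,c,d\}$, where $j$ is ternary, $f$ and $g$
are binary, and $c$ and $d$ are constants. A {\em term\/} is a finite ground
term over $\Sigma$, viewed as a labelled ordered tree. The subterm of $t$ at
position $p$ is $t|_p$. Every position counts as an ancestor of itself. Two
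positions are {\em incomparable\/} if neither is an ancestor of the other.

A {\em context\/} is a term in which exactly one leaf is a hole $\hole$.
Filling the hole of $P$ with a term $t$ or a context $Q$ gives the term $P(t)$
or the context $PQ$. We call $P$ a {\em prefix\/} and $Q$ a {\em suffix\/} of
$PQ$. The size $|\cdot|$ is the number of positions other than the hole. The
{\em spine\/} of a context consists of the proper ancestors of its hole. The
{\em context above\/} a position $p$ of $t$ is obtained by replacing $t|_p$
with a hole. The suffixes of a context correspond to the ancestors of its
hole. In particular, of two suffixes of a context, one is a suffix of the
other.

\begin{lemma}\label{unroll}
Let $K\neq\hole$ and $U$ be contexts such that $KU(c)=U(r)$ for some term $r$.
Then $U=K^iK_0$, where $i\geq0$ and $K_0$ is a proper prefix of $K$.
\end{lemma}

\begin{proof}
Consider the holes of $K$ and $U$ as positions of the term $KU(c)$. If they
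were incomparable, then $U(c)$ would be a subterm of $U$ not containing the
hole, which is impossible by size. So either $U$ is a proper prefix of $K$, or
$U=KU_1$. In the second case $KU_1(c)=U_1(r)$, and we use induction on $|U|$.
\end{proof}

\section{Context Unification}

An {\em expression\/} is built from the symbols of $\Sigma$, first-order
variables, and unary context variables. A {\em context equation\/} is a pair
of expressions. A {\em solution\/} assigns terms to the first-order variables
and contexts to the context variables, so that both sides evaluate to the same
term. The size of that term is the {\em size\/} of the solution.

\begin{theorem}\label{main}
The following problem is $\PSPACE$--complete under polynomial-time many-one
reductions.

INPUT: A context equation over $\Sigma$.

QUESTION: Does it have a solution?
\end{theorem}

\begin{theorem}\label{size}
For every $n\geq1$ there is a solvable context equation over $\Sigma$, of size
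polynomial in $n$, all of whose solutions have size at least $2^{2^n-1}$.
\end{theorem}

Je\.z \cite{jez14} proved that context unification over finite signatures is
in $\PSPACE$, so only the lower bounds concern us. Their proofs remain valid
for every signature containing $\Sigma$, and they use no first-order
variables.

We allow some abbreviations. A system of equations is equivalent to a single
equation, since $L=R$ and $L'=R'$ together say that $g(L,L')=g(R,R')$. An
equality $P=Q$ between contexts is equivalent to $P(c)=Q(c)$ and $P(d)=Q(d)$,
because the hole of $P$ is the only position where $P(c)$ and $P(d)$ differ.
With one fresh context variable $Z$ we can then say that $P$ is a prefix of
$Q$ (by $Q=PZ$), that $P$ is a suffix of $Q$ (by $Q=ZP$), or that $s$ is a
subterm of $t$ (by $t=Z(s)$). When a solution is fixed, we use the same letter
for an expression and for its value.

We shall reduce from the following problem, which we call {\em guarded flips}.
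A {\em literal\/} is a pair $(l,b)$ asserting that $x_l=b$, where
$b\in\{0,1\}$. Empty clauses and empty conjunctions are allowed.

\begin{proposition}\label{flips}
The following problem is $\PSPACE$--hard.

INPUT: An assignment to Boolean variables $x_1,\ldots,x_n$, $n\geq1$, and
formulae $\Phi_1,\ldots,\Phi_{n+1}$ in conjunctive normal form, where $\Phi_k$
does not mention $x_k$ for $k\leq n$.

QUESTION: If $x_k$ may be flipped whenever $\Phi_k$ is true, can we reach an
assignment satisfying $\Phi_{n+1}$?
\end{proposition}

\begin{proof}
Given a 3-CNF formula $\phi$ and two satisfying assignments, it is
$\PSPACE$--complete to decide whether they are connected by single flips
through satisfying assignments \cite{gkmp09}. We may assume that no clause of
$\phi$ contains complementary literals. Let $\Phi_k$ consist of the clauses
mentioning $x_k$, each with its $x_k$-literal removed. Flipping $x_k$ in a
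satisfying assignment preserves $\phi$ if and only if $\Phi_k$ is true. We
start at the first assignment and describe the second one by unit clauses in
$\Phi_{n+1}$.
\end{proof}

\section{Networks and Plays}

A {\em network\/} consists of the following items.
\begin{itemize}
\item A finite directed multigraph with vertex set $V$, $|V|\geq2$. Every
vertex has at least one outgoing arc and at most two incoming arcs. The
incoming arcs of each vertex are numbered.
\item A partition of $V$ into non-empty {\em modes}. The mode containing $v$
is denoted by $M(v)$.
\item A set of pairwise disjoint {\em links\/} $\{v,\ov\}$, each joining
vertices of different modes. The modes, with the links as edges, must form a
tree. Links are unrelated to arcs.
\item A {\em goal\/} $\omega\in V$ and a start configuration, as defined next.
\end{itemize}

A {\em configuration\/} is a triple $(M,v,\pi)$. Here $M$ is a mode, $v$ is a
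vertex, and $\pi$ assigns to each vertex one of its outgoing arcs, its {\em
pointer}. We require that following the pointers leads from every vertex to
$v$. Thus the pointers form exactly one cycle, and $v$ lies on it. The
configuration is {\em live\/} if $v\in M$. There are three kinds of moves.
\begin{description}
\item[Walk.] Replace $v$ by the end of the arc $\pi(v)$.
\item[Turn.] If $v\in M$, replace $\pi(v)$ by any arc leaving $v$.
\item[Cross.] If $v\in M$ and $\{v,\ov\}$ is a link, replace $M$ by $M(\ov)$.
\end{description}
Each move produces a configuration again. The start configuration
$(M_0,h,\pi_0)$ is required to be live. A {\em winning play\/} is a sequence
of moves from it to a live configuration with vertex $\omega$.

Seen from a mode $M$, every link has a {\em near end\/} and a {\em far end},
according to the distances from $M$ in the tree of modes.

\section{From Networks to a Single Equation}\label{sec:eq}

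Fix a network. We use a context variable $X_v$ for every vertex $v$ and a
context variable $U_\alpha$ for every arc $\alpha$.

Let $\nu_0=d$ and $\nu_{i+1}=g(d,\nu_i)$. We number the vertices and the
modes, so that $\nu_v$ and $\nu_M$ are defined. The {\em tag\/} of $v$ is the
term $\tau_v=f(\nu_v,d)$. It contains neither $j$ nor $c$. For a mode
$M=\{v_1,\ldots,v_k\}$ put
\[
 B_M=f\bigl(\nu_M,\;g(X_{v_1}(c),g(X_{v_2}(c),\ldots,g(X_{v_k}(c),c)\ldots))\bigr).
\]
For $v\in M$ let $B^v$ be obtained from $B_M$ by replacing $X_v(c)$ with
$X_v(\hole)$. Thus $B^v$ denotes a context with suffix $X_v$, and
$B^v(c)=B_M$.

We need one particular family of contexts $X^0=(X^0_v)_{v\in V}$. It is
defined recursively, starting at the leaves of the tree of modes. If $u$ is
the near end of a link $\{u,\bar u\}$ seen from $M(\omega)$, then $X^0_u$ is
the value of $B^{\bar u}$. For all other vertices $X^0_u=\hole$. Let $\gamma$
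be the value of $B_{M(\omega)}$ under $X^0$. Every mode contributes to
$\gamma$ once, so $\gamma$ has polynomial size. It contains no $j$. It
contains no tag either, since the second argument of each $f$ in $\gamma$
begins with $g$. We abbreviate
\[
 J_v(s_1,s_2)=j\bigl(s_1,s_2,g(\tau_v,\gamma)\bigr).
\]

Now let $(M,v,\pi)$ be a live configuration. The arcs $\pi(u)$ with $u\neq v$
form a spanning tree directed towards $v$. All other arcs are called {\em
free}. By recursion along this tree we define expressions
$T_w=X_w(J_w(s_1,s_2))$, where
\[
 s_i=\begin{cases}
 T_u & \text{if the $i$-th arc entering $w$ is a tree arc and leaves $u$},\\
 U_\alpha(c) & \text{if the $i$-th arc entering $w$ is a free arc $\alpha$},\\
 d & \text{if $w$ has no $i$-th incoming arc.}
 \end{cases}
\]
Put $T(v,\pi)=T_v$. Each $X_w$ occurs in this expression exactly once. With
one more context variable $D$, the system $E(M,v,\pi)$ consists of the
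following conditions.
\begin{description}
\item[(E1)] $T(v,\pi)=D(B_M)$.
\item[(E2)] If a free arc $\alpha$ leaves $u$, then $U_\alpha$ is a prefix of
$X_u$.
\item[(E3)] If $u$ is the near end of a link $\{u,\bar u\}$ seen from $M$,
then $B^{\bar u}$ is a suffix of $X_u$.
\item[(E4)] Every tag is a subterm of $X_\omega(c)$.
\end{description}
The system does not depend on $\pi(v)$. We let $E_0=E(M_0,h,\pi_0)$. It can be
written as a single context equation in polynomial time.

Two observations on (E3) will be used repeatedly. First, if $v\in M$, then
$X_v$ occurs in (E3) only in the condition for the link containing $v$, if
there is such a link. Second, passing from $M$ to $M(\ov)$ exchanges the near
and far ends of the link $\{v,\ov\}$, and of no other link.

\section{From Plays to Solutions}

Solutions are built backwards along a play. Each step makes one unknown
longer.

\begin{lemma}\label{lift}
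Let $(M,v,\pi)$ be live, and let values be given which satisfy {\rm(E1)}. Let
$C$ be the value of $B^v$. Then {\rm(E1)} remains true if the value of $X_v$
is replaced by $DC$.
\end{lemma}

\begin{proof}
Let $Y$ be the old value of $X_v$, and let $Y(s)$ be the old value of
$T(v,\pi)$. By (E1) we have $Y(s)=DC(c)$. So the new value of $X_v(c)$ is
$Y(s)$, and the new value of $B_M$ is $C(s)$. The term $s$ does not depend on
$X_v$. Hence both sides of (E1) become $DC(s)$.
\end{proof}

\begin{example}
The same mechanism is visible in the equation
$X(g(c,f(c,c)))=D(f(X(c),c))$. It is solved by $X=\hole$ and $D=g(c,\hole)$.
Replacing $X$ by $D(f(X(\hole),c))$ again and again gives the solutions
$X=P^i$, where $P=g(c,f(\hole,c))$.
\end{example}

\begin{proposition}\label{complete}
If the network has a winning play, then $E_0$ is solvable.
\end{proposition}

\begin{proof}
Call a solution of $E(M,v,\pi)$ {\em good\/} if $U_\alpha$ is a prefix of $D$
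for every arc $\alpha$ leaving $v$. We show by backward induction that every
live configuration of the play has a good solution.

For the last configuration we begin with $X=X^0$ and all $U_\alpha=\hole$.
Then (E2) and (E3) hold. The value $t$ of $T(\omega,\pi)$ contains $\gamma$,
which is the value of $B_{M(\omega)}$. So we can choose $D$ to satisfy (E1).
Now apply Lemma~\ref{lift}. The old $X_\omega$ is a suffix of the new one, so
(E3) is preserved, and (E2) is trivial. The new value of $X_\omega(c)$ is $t$,
which contains all tags. This gives (E4), and the solution is good.

Consider two consecutive live configurations of the play, the first being
$(M,v,\pi)$. A turn does not change the system. Otherwise the second one is
$(M',w,\pi)$, reached by walks, possibly preceded by one crossing. If $w=v$,
there was no crossing and nothing has changed. So let $w\neq v$, and put
$\alpha=\pi(v)$ and $\beta=\pi(w)$. Both arcs lie on the cycle of $\pi$.
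Cutting the cycle at these two arcs gives context expressions $K_1$ and $K_2$,
beginning with $X_w$ and $X_v$ respectively, such that
\[
 T(w,\pi)=K_1K_2U_\beta(c),\qquad T(v,\pi)=K_2K_1U_\alpha(c).
\]

Take a good solution of $E(M',w,\pi)$, and write its equation (E1) as
$T(w,\pi)=D'(B_{M'})$. The variable $U_\alpha$ does not occur in this system.
Give it the value $K_2U_\beta$. Then
\[
 T(v,\pi)=K_2\bigl(T(w,\pi)\bigr)=K_2D'(B_{M'}).
\]
If $M'=M$, let $G=\hole$. Otherwise $M'=M(\ov)$, and (E3) for $M'$ says that
$B^v$ is a suffix of $X_{\ov}$. In this case define $G$ by $B^{\ov}=GB^v$. In
both cases $B_{M'}=G(B_M)$. Hence $D=K_2D'G$ satisfies (E1) for $(M,v,\pi)$.

We apply Lemma~\ref{lift} and check the remaining conditions. Since $U_\beta$
is a prefix of $D'$, the context $U_\alpha$ is a prefix of $D$. Every other
arc $\varepsilon$ leaving $v$ is free for $(M',w,\pi)$. So $U_\varepsilon$ is
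a prefix of the old $X_v$, hence of $K_2$, hence of $D$. Since $D$ is a prefix
of the new $X_v$, we obtain goodness and (E2) for the arcs leaving $v$. The
other conditions in (E2) are inherited.

The old $X_v$ is a suffix of the new one. This preserves (E4), and it
preserves (E3) if $M'=M$. If $M'\neq M$, the new $X_v$ equals $K_2D'B^{\ov}$.
This is the condition required by (E3) for the link $\{v,\ov\}$. The
conditions for the other links are unchanged.
\end{proof}

\section{Stubs, Nodes, and States}

We now turn to arbitrary solutions of $E_0$. The expressions $T(v,\pi)$ are
too rigid to describe them, so we generalize.

Let $X=(X_v)_{v\in V}$ be a family of contexts. The {\em $v$-terms\/} with
respect to $X$ are defined inductively.
\begin{itemize}
\item If $U$ is a prefix of $X_v$, then $U(c)$ is a $v$-term. It is called a
{\em stub}.
\item Suppose that, for $i=1,2$, either the $i$-th arc entering $v$ leaves $u$
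and $s_i$ is a $u$-term, or there is no such arc and $s_i=d$. Then
$X_v(J_v(s_1,s_2))$ is a $v$-term. It is called {\em full}.
\end{itemize}
A $v$-term is full if and only if its size exceeds $|X_v|+1$. Therefore a full
$v$-term $t$ decomposes uniquely into full terms and stubs. The occurrences of
full terms in this decomposition are the {\em nodes\/} of $t$, and $t$ itself
is the {\em root node}.

A node $X_u(J_u(s_1,s_2))$ has {\em type\/} $u$ and {\em arguments\/}
$s_1,s_2$. The displayed copy of $X_u$ is its {\em block}, and the position of
the displayed $j$ is its {\em junction}. A node other than the root node is an
argument of another node. We say that it {\em hangs on\/} the corresponding
arc. For each stub we fix a representation $U(c)$ and call the copy of $U$ its
block. A position of $t$ is {\em open\/} if it belongs to a block.

A {\em state\/} is a triple $(M,X,t)$ such that $X$ satisfies (E3) for $M$ as
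well as (E4), and $t$ is a full term of a specified type which has $B_M$ as a
subterm. A solution of $E_0$ gives the state $(M_0,X,T(h,\pi_0))$. It has one
node of each type, and the nodes other than the root node hang on arcs of
$\pi_0$.

The next lemma says that the tags cannot be supplied by the unknowns alone.

\begin{lemma}\label{tags}
Let $(M,X,t)$ be a state. Every occurrence of $B_M$ in $t$ contains the
junction of a node of each type.
\end{lemma}

\begin{proof}
Fix an occurrence of $B_M$, at position $q$. By (E3) and induction along the
tree of modes, $B_{M'}$ is a subterm of $B_M$ for every mode $M'$. So for each
vertex $v$ we can fix an occurrence of $X_v(c)$ below $q$ whose parent is
labelled $g$. A block belonging to a $v$-term is a prefix of $X_v$. We map its
positions to the corresponding positions in the fixed occurrence of $X_v(c)$.
This defines a label-preserving map $\varphi$ from the open positions to the
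positions below $q$. It has two properties.
\begin{enumerate}
\item If an open position $p$ is not the top of its block, then its parent is
open, and $\varphi$ maps that parent to the parent of $\varphi(p)$.
\item If $p$ is the top of its block, then the parent of $\varphi(p)$ is
labelled $g$, whereas $p$ has no parent or has a parent labelled $j$.
\end{enumerate}

We claim that $\varphi$ has no periodic point. Otherwise choose one of minimal
depth. Its orbit contains the top $p$ of a block, since else its parent would
be periodic by the first property. The parent of $\varphi(p)$ is labelled $g$.
But an open position whose parent is labelled $g$ is not a top, so its image
again has a parent labelled $g$. Going once around the orbit, we find that the
parent of $p$ is labelled $g$. This contradiction proves the claim.

Let $w\in V$. By (E4) there is a position $p$ below $q$ with $t|_p=\tau_w$.
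Suppose that $p$ is open. The hole of its block is filled by a term beginning
with $j$ or $c$, and these symbols do not occur in $\tau_w$. So this
occurrence of $\tau_w$ lies entirely in the block, and
$t|_{\varphi(p)}=\tau_w$. By the claim, iterating $\varphi$ leads to an
occurrence of $\tau_w$ below $q$ whose top is not open.

This occurrence lies in the third subterm $g(\tau_u,\gamma)$ of the junction
of some node, of type $u$ say. As $\gamma$ contains no tag, we have $u=w$.
Finally, $B_M$ contains at least two different tags, so $q$ does not lie
inside that third subterm. Hence $q$ is an ancestor of the junction.
\end{proof}

\section{Trimming and Shortening}

We define two operations on states. The first, {\em trimming}, replaces $t$ by
the node given in the following lemma.

\begin{lemma}\label{trim}
Let $(M,X,t)$ be a state. There is a node $X_v(s)$ of $t$, of type $v$, with
the following properties.
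\begin{enumerate}
\item We have $v\in M$.
\item The term $X_v(s)$ has nodes of all types, and its root node is its only
node of type $v$.
\item There are contexts $D$, $C$, $Y$ such that $X_v=DC$ and $X_v(c)=Y(s)$,
where $C$ is obtained from $B_M$ by replacing the displayed subterm $X_v(c)$
with $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q$ be the position of an occurrence of $B_M$. It is labelled $f$, and it
is an ancestor of a junction by Lemma~\ref{tags}. Hence it lies on the spine
of the block of some node $X_v(s)$. Cutting the block at $q$ gives $X_v=DC$
with $C(s)=B_M$. By Lemma~\ref{tags}, the term $X_v(s)$ has nodes of all
types.

The term $s$ begins with $j$. So the hole of $C$ lies in one of the displayed
subterms $X_u(c)$ of $B_M$, where $u\in M$. That is, $X_u(c)=Y(s)$ for a
context $Y$. In particular $|s|\leq|X_u|+1$, so $s$ contains no node of type
$u$. Therefore the only node of type $u$ in $X_v(s)$ is its root node, and
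$u=v$.
\end{proof}

For the rest of this section we keep the notation of Lemma~\ref{trim} and
assume $v\neq\omega$. {\em Shortening\/} replaces $X$ by the family $X'$ with
$X'_v=Y$ and $X'_u=X_u$ for $u\neq v$. It replaces the trimmed term $X_v(s)$
by
\[
 t'=Y(s)=X_v(c).
\]
Note that $|t'|<|X_v(s)|$, and that $C$ is the value of $B^v$ under $X'$. The
next two lemmas show that we obtain a state again.

\begin{lemma}\label{mode}
There is a mode $M'$ such that $X'$ satisfies {\rm(E3)} for $M'$ as well as
{\rm(E4)}, and the value of $B_{M'}$ under $X'$ is a subterm of $t'$. Either
$M'=M$, or $v$ belongs to a link and $M'=M(\ov)$.
\end{lemma}

\begin{proof}
Condition (E4) is unaffected, since $v\neq\omega$. The term $t'=DC(c)$
contains $C(c)$, which is the new value of $B_M$. If $v$ belongs to no link,
we take $M'=M$. Otherwise the value $C'$ of $B^{\ov}$ is the same under $X$
and $X'$, and it is a suffix of $X_v$ by (E3). If $C'$ is a suffix of $Y$, we
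again take $M'=M$.

In the remaining case $Y$ is a proper suffix of $C'$. Both $C$ and $C'$ are
suffixes of $X_v$. Both begin with $f$, and they are different because
$\nu_M\neq\nu_{M(\ov)}$. The suffixes strictly between $Y$ and $C$ begin with
$g$. Hence $C$ is a proper suffix of $C'$. The suffixes strictly between
$X_{\ov}$ and $C'$ also begin with $g$. Hence $C$ is a suffix of $X_{\ov}$.
This is the condition for the link $\{v,\ov\}$ seen from $M'=M(\ov)$. The
conditions for the other links are unchanged, and $B_{M'}=C'(c)$ is a subterm
of $t'=X_v(c)$.
\end{proof}

The term $t'$ differs from $X_v(s)$ only in the block of the root node. So we
may regard the nodes and stubs of $X_v(s)$ as parts of $t'$, and we call them
{\em old}. The old stubs of type $v$ need attention, because a prefix of $X_v$
need not be a prefix of $Y$. They may unfold into new nodes.

An argument of an old node, at position $p$ of $t'$, is {\em heavy\/} if
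$|t'|_p|>|t'|_q|$ for every position $q$ incomparable with $p$. We say that a
node $\eta'$ {\em copies\/} an old node $\eta$ if the following conditions
hold.
\begin{itemize}
\item They have the same type.
\item Unless this type is $v$, they hang on the same arc.
\item For $i=1,2$, their $i$-th arguments are equal as terms, unless the
$i$-th argument of $\eta$ is heavy.
\end{itemize}

\begin{lemma}\label{copy}
The term $t'$ is a full $v$-term with respect to $X'$. The old nodes are among
its nodes, and each of its nodes copies an old node.
\end{lemma}

\begin{proof}
Old stubs of types other than $v$ are still stubs, and an old node copies
itself. So it suffices to show that every old stub $S=U(c)$ of type $v$ is a
$v$-term with respect to $X'$, all of whose nodes (if any) copy old nodes. We
use induction on $|S|$.

Let $K$ be the context above $S$ in $t'$. Since $U$ is a prefix of $X_v$ and
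$t'=X_v(c)$, we have $KU(c)=U(r)$ for some $r$. Thus Lemma~\ref{unroll}
applies. Let $\eta_0,\ldots,\eta_m$ be the old nodes on the path from the root
to $S$, and let $w_0=v,w_1,\ldots,w_m$ be their types. Then
$K=L_0\cdots L_m$, where
\[
 L_i=X'_{w_i}(J_{w_i}(\hole,r_i))\quad\text{or}\quad
 L_i=X'_{w_i}(J_{w_i}(r_i,\hole)),
\]
and $r_i$ is the argument of $\eta_i$ which is off the path. By
Lemma~\ref{unroll}, $U$ is the product of finitely many initial factors of the
periodic sequence $L_0,\ldots,L_m,L_0,\ldots$, followed by a proper prefix $P$
of the next factor. If that factor is $L_k$, then $P$ is a prefix of
$X'_{w_k}$. So $P(c)$ is a stub of type $w_k$.

Suppose that $L_i$ occurs as a complete factor of $U$. Then $r_i$ is a proper
subterm of $S$, so the old stubs in $r_i$ are smaller than $S$. By induction,
$r_i$ is $d$ or a term of the required type with respect to $X'$, and its
nodes copy old nodes. The hole of $L_m$ corresponds to an arc leaving $v$, so
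it may be filled by a $v$-term. It follows that $S$ is a $v$-term with respect
to $X'$.

It remains to consider the node of $S$ contributed by a complete factor $L_i$.
It has type $w_i$, and for $i>0$ it hangs on the same arc as $\eta_i$. It
shares the argument $r_i$ with $\eta_i$. Let $p$ be the position in $t'$ of
the other argument of $\eta_i$. The context above $p$ is $L_0\cdots L_i$,
which is a prefix of $U$. So every subterm of $t'$ at a position incomparable
with $p$ is a proper subterm of $S$. As $S$ is a subterm of $t'|_p$, this
argument is heavy. Hence the node copies $\eta_i$.
\end{proof}

\section{Runs}

Take a solution of $E_0$ and the state given by it. We trim and shorten
alternately, and we stop when trimming produces a root node of type $\omega$.
The terms get smaller in each round, so this must happen eventually. We call
the sequence of trimmed states a {\em run}. For $1\leq r\leq\ell$ let $M_r$ be
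the mode of the $r$-th trimmed state, $t_r$ its term, and $v_r$ the type of
its root node. We say that $v_r$ {\em fires\/} at time $r$. Let $A_r$ be the
set of arcs on which nodes of $t_r$ hang.

A vertex $u$ is a {\em switch\/} if its incoming arcs come from two different
vertices $a,a'\neq u$, neither of which has another outgoing arc. We call $a$
and $a'$ the {\em guards\/} of $u$.

\begin{proposition}\label{run}
Every run has the following properties.
\begin{description}
\item[(R1)] We have $M_1=M_0$, $v_\ell=\omega$, and $v_r\in M_r$ for all $r$.
If $M_{r+1}\neq M_r$, then $v_r$ belongs to a link and $M_{r+1}=M(\bar v_r)$.
\item[(R2)] From every vertex there is a path to $v_r$ using only arcs of
$A_r$.
\item[(R3)] The set $A_1$ consists of pointers of $\pi_0$, and every arc in
$A_{r+1}\setminus A_r$ leaves $v_r$.
\item[(R4)] Let a switch $u$ fire at time $r$, and let $r'>r$. Suppose that
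during the times $r+1,\ldots,r'$ both guards of $u$ fire, but $u$ does not.
Then $A_{r'}$ contains at most one arc leaving $u$.
\end{description}
\end{proposition}

\begin{proof}
Property (R1) follows from Lemmas~\ref{trim} and~\ref{mode}. Property (R2)
holds because $t_r$ has nodes of all types. Property (R3) follows from
Lemma~\ref{copy}, since trimming introduces no new arcs.

We prove (R4). The term $t_r$ has nodes of both guard types, and the parent of
such a node has type $u$. The root node is the only node of type $u$, so both
of its arguments are full. When $t_r$ is shortened, at most one of these two
arguments is heavy, as their positions are incomparable. Let the $i$-th one be
non-heavy, and let $a$ be the corresponding guard. Consider two statements
about a full term.
\begin{description}
\item[(A)] All nodes of type $u$ have the same $i$-th argument, and this
argument is full.
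\item[(B)] The nodes of type $u$ hang on at most one arc in total.
\end{description}
By Lemma~\ref{copy}, statement (A) holds after the shortening at time $r$.

Trimming preserves each of (A) and (B). Shortening at a vertex other than $u$
preserves (B), by Lemma~\ref{copy}. Suppose that (A) holds and (B) fails
before such a shortening. Then there are at least two old nodes of type $u$.
Their $i$-th arguments are equal terms at different positions, and such
positions are incomparable. Thus none of these arguments is heavy. By
Lemma~\ref{copy}, all nodes of type $u$ still have this same $i$-th argument
afterwards. It is still full, because old nodes remain nodes. So (A) is
preserved in this case.

Hence (A) or (B) holds for each of $t_{r+1},\ldots,t_{r'}$, and once (B) holds
it persists up to time $r'$. When $a$ fires, the trimmed term has a node of
type $u$, and its only node of type $a$ is the root node. So (A) fails at that
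time, and (B) holds.
\end{proof}

\begin{remark}
We do not claim the converse of Proposition~\ref{complete} for all networks.
Several stubs of $v_r$ may unfold at once, and then $A_{r+1}$ may contain
several arcs leaving $v_r$. For the network of the next section, (R4) excludes
this at every place where it would matter.
\end{remark}

\section{The Network for Guarded Flips}

Consider an instance of guarded flips. For $1\leq k\leq n+1$ write
$\Phi_k=C_{k,1}\wedge\cdots\wedge C_{k,m_k}$. The vertices of our network are:
\begin{itemize}
\item the start vertex $h$;
\item for each variable $x_l$, the vertices $a_l,a'_l,u_l,y_l,z_l$;
\item for each $k\leq n+1$, the vertices $w_{k,0},\ldots,w_{k,m_k}$ and
$e_{k,1},\ldots,e_{k,m_k+1}$;
\item for each literal $\lambda$ of each clause $C_{k,i}$, a {\em selector\/}
$\sigma_{k,i,\lambda}$.
\end{itemize}
The goal is $\omega=e_{n+1,m_{n+1}+1}$. For all meaningful indices there are
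arcs
\[
\begin{array}{llll}
 a_l\to u_l, & a'_l\to u_l, & y_l\to h, & y_l\to z_l,\\
 z_l\to a_l, & z_l\to a'_l, & h\to w_{k,0}, & w_{k,i}\to e_{k,i+1},\\
 e_{k,i}\to a_l, & \sigma_{k,i,\lambda}\to w_{k,i}.
\end{array}
\]
In addition, for each literal $\lambda=(l,b)$ there is a directed path from
$u_l$ to $y_l$, the {\em track\/} of $\lambda$. Its inner vertices are all the
selectors $\sigma_{k,i,\lambda}$, arranged so that the index $i$ does not
increase along the path. Thus $u_l$ is a switch with guards $a_l$ and $a'_l$.
Its two outgoing arcs represent the two values of $x_l$.

The modes are
\[
\begin{array}{ll}
 M_0=\{h,w_{1,0},\ldots,w_{n+1,0}\},\\
 M_{k,i}=\{e_{k,i},w_{k,i}\}\cup\{\sigma_{k,i,\lambda}\mid\lambda\in C_{k,i}\}
   & (k\leq n+1,\ 1\leq i\leq m_k),\\
 M_{k,m_k+1}=\{e_{k,m_k+1},y_k\} & (k\leq n),\\
 M_{k,m_k+2}=\{a'_k,z_k\} & (k\leq n),\\
 M_{k,m_k+3}=\{a_k,u_k\} & (k\leq n),\\
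 M_{n+1,m_{n+1}+1}=\{\omega\}.
\end{array}
\]
The links are $\{w_{k,i},e_{k,i+1}\}$ for $k\leq n+1$ and $0\leq i\leq m_k$,
together with $\{y_k,a'_k\}$ and $\{z_k,a_k\}$ for $k\leq n$. So the tree of
modes consists of $n+1$ paths $M_0,M_{k,1},M_{k,2},\ldots$ issuing from $M_0$.
We call them {\em branches}.

Some vertices have more than two incoming arcs. As long as this happens, we
redirect two such arcs to a new vertex, which has a single arc to the original
one. The new vertices are put into $M_0$ and belong to no link. They are
simply passed in a walk or a path, and we suppress them from now on. The
tracks and the switches $u_l$ are not affected.

A configuration $(M_0,h,\pi)$ is {\em at rest\/} for an assignment $\xi$ if
each $u_l$ points into the track of $(l,\xi(x_l))$, each selector points along
its track, and each $y_l$ points to $h$. The remaining pointers are arbitrary;
every vertex leads to $h$ in any case. As start configuration we take one
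which is at rest for the given assignment. The network can be computed in
polynomial time.

\section{From Flips to Plays}

\begin{lemma}\label{play}
Let a configuration be at rest for $\xi$, and let $\xi$ satisfy $\Phi_k$. If
$k\leq n$, we can reach a configuration at rest for the assignment obtained by
flipping $x_k$. If $k=n+1$, we can reach a live configuration with vertex
$\omega$.
\end{lemma}

\begin{proof}
Write $m$, $e_i$, $w_i$ for $m_k$, $e_{k,i}$, $w_{k,i}$. Choose a true literal
$\lambda_i$ in each clause $C_{k,i}$, and let $\sigma_i$ be the corresponding
selector. A selector is {\em diverted\/} if it does not point along its track.

{\em Entering the branch.} Turn $h$ to $w_0$, walk there, cross, and walk to
$e_1$. Then do the following for $i=1,\ldots,m$. Turn $e_i$ to $a_l$, where
$\lambda_i=(l,b)$, and walk via $u_l$ along the track of $\lambda_i$ to
$\sigma_i$. This is possible because any previously diverted selector on this
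track has a smaller index and therefore comes later. Turn $\sigma_i$ to $w_i$,
walk there, cross, and walk to $e_{i+1}$. In the end we are at $e_{m+1}$ in
the mode $M_{k,m+1}$. For $k=n+1$ we are done.

{\em Flipping.} Let $k\leq n$. No selector on the tracks of $x_k$ is diverted,
since $\Phi_k$ does not mention $x_k$. We make the following moves.
\begin{enumerate}
\item Turn $e_{m+1}$ to $a_k$, walk to $y_k$, turn it to $z_k$, and cross.
\item Walk to $z_k$, turn it to $a_k$, and cross.
\item Walk to $u_k$ and turn it into its other track. Walk via $y_k$ and $z_k$
to $a_k$, and cross.
\item Walk to $z_k$, turn it to $a'_k$, walk to $a'_k$, and cross.
\item Walk to $y_k$ and turn it back to $h$.
\end{enumerate}
We are in the mode $M_{k,m+1}$ again. All $\lambda_i$ are still true.

{\em Leaving the branch.} We proceed for $i=m,m-1,\ldots,0$. At the beginning
of round $i$ the mode is $M_{k,i+1}$, the current vertex lies on a track, and
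the diverted selectors are exactly $\sigma_1,\ldots,\sigma_i$.

For $r\leq i$, the pointers lead from $e_r$ into the track of $\lambda_r$.
They leave it at some $\sigma_{r'}$ with $r\leq r'\leq i$ and continue to
$e_{r'+1}$. Hence they lead from each of $e_1,\ldots,e_i$ to $e_{i+1}$. From a
vertex on a track they lead to a diverted selector or to $h$, and so again to
$e_{i+1}$.

We can therefore walk to $e_{i+1}$ and cross. From there the pointers lead
into a track, and thus back to $e_{i+1}$. If $i\geq1$, they must pass through
$\sigma_i$. We stop there and turn $\sigma_i$ back along its track, which
completes the round. If $i=0$, they pass through $h$. We stop there, in the
mode $M_0$, and the configuration is at rest.
\end{proof}

By Lemma~\ref{play} and Proposition~\ref{complete}, the equation $E_0$ is
solvable for every positive instance of guarded flips.

\section{From Runs to Flips}

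For the converse, suppose that $E_0$ is solvable and fix a run. A time $r$ is
{\em central\/} if $M_r=M_0$. By (R1), time $1$ is central and time $\ell$ is
not.

\begin{lemma}\label{value}
At a central time $r$, the set $A_r$ contains exactly one arc leaving each
$u_l$.
\end{lemma}

\begin{proof}
Since $v_r\neq u_l$, there is at least one such arc by (R2). If $u_l$ has not
fired yet, there is at most one by (R3). Otherwise consider the last firing of
$u_l$ before time $r$. It takes place in the last mode of branch $l$. To
return to $M_0$, the run has to pass the links $\{z_l,a_l\}$ and
$\{y_l,a'_l\}$ towards $M_0$. By (R1), this requires that $a_l$ and $a'_l$
fire. Now (R4) applies.
\end{proof}

Thus a central time $r$ determines an assignment $\xi_r$, and $\xi_1$ is the
given assignment.

\begin{lemma}\label{legal}
If $r<r'$ are consecutive central times, then $\xi_{r'}$ is equal to $\xi_r$
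or arises from it by one permitted flip. If $r$ is the last central time, then
$\xi_r$ satisfies $\Phi_{n+1}$.
\end{lemma}

\begin{proof}
Let $r'$ be the next central time after $r$, or $r'=\ell$ if there is none.
All modes at the times $r,\ldots,r'$ lie on one branch, say branch $k$. For
$l\neq k$, the vertex $u_l$ does not fire during these times. By (R3), the
only arc leaving $u_l$ which can occur in $A_r,\ldots,A_{r'}$ is the one
representing $\xi_r(x_l)$. Likewise $x_k$ keeps its value unless $u_k$ fires.

So it is enough to show that $\xi_r$ satisfies $\Phi_k$ whenever the run
reaches the mode $M_{k,m_k+1}$ during these times. In that case (R1) shows
that each $w_{k,i}$ with $1\leq i\leq m_k$ fires at some time $q$ between $r$
and $r'$. By (R2) there is a path from $h$ to $w_{k,i}$ in $A_q$. Its last arc
comes from a selector $\sigma_{k,i,\lambda}$, where $\lambda=(l,b)$ belongs to
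$C_{k,i}$. A selector can be entered only along its track. Hence the path
contains the first arc of the track of $\lambda$. Since $l\neq k$, we conclude
that $\xi_r(x_l)=b$. Thus every clause of $\Phi_k$ is true under $\xi_r$.
\end{proof}

We have shown that $E_0$ is solvable if and only if the instance of guarded
flips is positive. In view of Proposition~\ref{flips}, the proof of
Theorem~\ref{main} is complete.

\section{The Size of Solutions}

\begin{lemma}\label{growth}
If a positive instance of guarded flips needs at least $k$ flips, then every
solution of $E_0$ has size at least $2^k$.
\end{lemma}

\begin{proof}
Take a solution and a run obtained from it. Let $S_r$ be the sum of the sizes
$|X_v|$, $v\in V$, at time $r$. The sequence $(S_r)$ is non-increasing. We
have $S_\ell\geq1$ by (E4), and the size of the solution is at least $S_1$.

Let $r<\ell$. In Lemma~\ref{trim} we have $X_{v_r}(c)=Y(s)$, and $s$ contains
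a block of every type other than $v_r$, as well as at least two further
positions. Hence $|X_{v_r}|>S_{r+1}$, where the left side is measured at time
$r$. If $r+1<\ell$ and $v_{r+1}\neq v_r$, then $X_{v_{r+1}}$ is the same at
the times $r$ and $r+1$, and so
\[
 S_r\geq|X_{v_r}|+|X_{v_{r+1}}|>S_{r+1}+S_{r+2}\geq2S_{r+2}.
\]
By Lemma~\ref{legal}, there are at least $k$ pairs $r<r'$ of consecutive
central times with $\xi_r\neq\xi_{r'}$. For each such pair we have
$M_{r+1}\neq M_0$. Therefore $v_{r+1}\neq v_r$ and $r+2\leq r'$, which gives
$S_r\geq2S_{r'}$. It follows that $S_1\geq2^k$.
\end{proof}

To prove Theorem~\ref{size} we use the classical Chinese rings puzzle. Let
$\Phi_1$ be true, and for $2\leq k\leq n$ let $\Phi_k$ say that $x_{k-1}=1$
and $x_1=\cdots=x_{k-2}=0$. We start with all variables equal to $0$, and we
let $\Phi_{n+1}$ describe the assignment in which only $x_n$ is $1$. The
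permitted flips are exactly the steps, forwards and backwards, of the
reflected Gray code. This code is a path through all $2^n$ assignments, and
our two assignments are its ends. So the instance is positive and needs
$2^n-1$ flips. Lemma~\ref{growth} now gives Theorem~\ref{size}.

\begin{remark}
A singleton tree grammar of size $m$, as used in \cite{lsv11}, generates a
term of size $2^{O(m)}$. So every such grammar for a solution of these
equations has size $2^{\Omega(n)}$. In particular, solvable context equations
need not have a solution with a grammar of polynomial size. This conclusion
depends on no assumption from complexity theory.
\end{remark}

\section{Conclusion}

The upper bound of Je\.z is optimal, and context unification is not in $\NP$
unless $\NP=\PSPACE$. Our argument depends on branching in two ways. The free
arcs need side branches to hold their stubs, and the unknowns of a mode sit in
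incomparable positions of $B_M$. Neither device is available for words. The
proof therefore gives no new lower bound for word equations, whose membership
in $\NP$ remains open; see \cite{yon26} for recent work on this question. Our
equations also use many occurrences of the same unknown. It would be
interesting to determine the complexity of quadratic context equations, which
are decidable by \cite{lev96}.

\end{document}
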